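# Large critical drifts: weak existence and uniqueness in law both fail in $L^\infty_tL^d_x$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Brownian SDEs with drift in the endpoint Ladyzhenskaya–Prodi–Serrin class $L^\infty_tL^d_x$ are not weakly well posed, in any dimension. For one drift in this class there is no weak solution, and for another uniqueness in law fails. Both statements hold for every initial law. For $\alpha$-stable noise with $\alpha\le1$ and $d\ge2$, we obtain non-uniqueness in law with a time-independent drift that is $(1-\alpha)$-Hölder, or bounded when $\alpha=1$. In contrast, for $\alpha=1$ we prove weak existence for every bounded measurable drift.

## 1. Introduction

Let $Z$ be a symmetric $\alpha$-stable Lévy process in $\mathbb R^d$, $0<\alpha\le2$, with
$$\mathbb E e^{i\xi\cdot Z_t}=e^{-t\psi(\xi)},\qquad \psi(\xi)\ge c|\xi|^\alpha,\quad c>0 .$$
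For $\alpha=2$, $Z$ is standard Brownian motion. For $t>0$, $Z_t$ has a density and full support. We study
$$X_t=X_0+\int_0^t b(s,X_s)\,ds+Z_t,\qquad 0\le t\le2. \tag{1}$$
The horizon can be changed by scaling. A *weak solution* is an adapted càdlàg pair $(X,Z)$ on a filtered space, with $Z$ a Lévy process for the filtration, such that $\int_0^2|b(s,X_s)|ds<\infty$ and (1) hold almost surely.

### Previous results

**Brownian noise.** Equation (1) is strongly well posed for $b\in L^q_tL^p_x$ with $d/p+2/q<1$ and $p\ge2$ [KR]. On the critical line $d/p+2/q=1$, the difficult case is the endpoint $L^\infty_tL^d_x$.

- Positive results at the endpoint assume time independence [K1], time continuity, small norm, or a condition on $\operatorname{div}b$ [BFGM, RZ]. Röckner and Zhao [RZ], who study weak solutions, write that they "have no answer to the full borderline case without an additional assumption on $b$".
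- Weak solutions exist if $d/p+1/q<1$ [BG]. Krylov [K2] treats equality for finite exponents, with a prescribed order of integration, and gives examples of non-existence with $d/p+1/q>1$.
- Existence also fails for $-\lambda x/|x|^2$ with $\lambda$ large [BFGM], but this field is not in $L^d$.
- Uniqueness in law fails for some supercritical drifts [GG, LR]. These examples do not reach the endpoint.
- Hess-Childs and Rowan [HR] disproved strong solvability for drifts of negative regularity. Luo and Zhao [LZ] recently found a divergence-free $b\in L^\infty_tL^d_x$ with no strong solution from the origin. In both works a weak solution exists and is unique in law.

**Stable noise, $\alpha<1$.** Uniqueness in law holds for $\beta$-Hölder drifts with $\beta>1-\alpha$ and can fail for $\beta<1-\alpha$ [TTW, Kul]. At $\beta=1-\alpha$, Zhao [Zh] proved uniqueness for small seminorm, for a class of noises including the isotropic one. He asked whether uniqueness fails for some $b\in C^{1-\alpha}(\mathbb R^d)$.

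**Stable noise, $\alpha=1$.** Chaudru de Raynal, Menozzi and Priola [CMP] proved weak well-posedness for bounded continuous drifts, extending [TTW, Ko]. For measurable drifts, the existence results known to us require a small drift [Ts] or $\psi(\xi)/|\xi|\to\infty$ [Kur].

### New results

Call a Borel drift $b$ *single-scale* if there is $U\in C_c^\infty(\mathbb R\times\mathbb R^d;\mathbb R^d)$ such that, for each $t$,
$$b(t,\cdot)=\ell^{1-\alpha}\,U(s,\cdot/\ell)\qquad\text{for some }s\in\mathbb R,\ \ell\in(0,1].$$
Such a drift is smooth and compactly supported at each time. It belongs to $L^\infty_tL^{d/(\alpha-1)}_x$ if $\alpha>1$, to $L^\infty_{t,x}$ if $\alpha=1$, and to $L^\infty_tC^{1-\alpha}_x$ if $\alpha<1$. For Brownian noise it belongs to $L^\infty_tL^d_x$, and even to the Lorentz class $L^\infty_tL^{d,1}_x$.

**Theorem 1.** Let $d\ge1$.

(a) For every $\alpha\in(0,2]$ there is a single-scale drift such that, for every initial law, (1) has two weak solutions with different laws.

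(b) For every $\alpha\in(1,2]$ there is a single-scale drift such that, for every initial law, (1) has no weak solution.

(c) Let $\alpha=2$ and $\delta>0$. The drift in (a) can be chosen so that every weak solution satisfies the Krylov estimates
$$\mathbb E\int_0^2|f(t,X_t)|\,dt\le C_{p,q}\|f\|_{L^q_tL^p_x}\qquad\text{for all }p,q\in(1,\infty)\text{ with }\frac dp+\frac2q\le2-\delta .$$

**Theorem 2.** Let $d\ge2$ and $\alpha\in(0,1]$. There is a bounded, time-independent Borel drift, $(1-\alpha)$-Hölder if $\alpha<1$, such that for every initial law (1) has two weak solutions with different laws.

This answers Zhao's question for $d\ge2$. For $\alpha=1$ it is a drift analogue of Nadirashvili's example for measurable diffusion matrices [Na].

**Theorem 3.** Let $d\ge1$ and $\alpha=1$. Let $X_t=X_0+\int_0^t\beta_s\,ds+Z_t$, with $\beta$ progressively measurable and $|\beta|\le M$. For every Borel set $G\subset[0,2]\times\mathbb R^d$ with $|G|<1$,
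$$\mathbb E\int_0^2\mathbf 1_G(t,X_t)\,dt\le\frac{C(1+M^2)}{\log(1/|G|)}, \tag{2}$$
where $C$ depends only on $d$ and the law of $Z$. Moreover, (1) has a weak solution for every bounded Borel $b$ and every initial law.

We do not treat time-independent drifts in $d=1$. The drift in Theorem 1(c) depends on $\delta$.

### Method

For Theorem 3 we start from the perturbation argument of [CMP]. At criticality, drift and noise have the same order, so one small parameter controls a perturbation at all scales at once. In [CMP] that parameter is the distance of $b$ from a frozen constant. The resulting estimate is transferred to an arbitrary solution by Krylov's device of mollifying the drift against the occupation measure.

We keep both the freezing and Krylov's mollification. The new observation is that the freezing errors need not be assumed small, because they are automatically square-summable over scales. A qualitative relative of this argument appears in [DR].

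For Theorems 1 and 2 we treat the noise as a perturbation. At every scale, the solution follows a prescribed deterministic flow with the same high probability. The failures are corrected by recursive majority voting, an idea from von Neumann's work on unreliable circuits [vN]. A choice made at an arbitrarily small scale then survives to scale one.

## 2. Preliminaries

Throughout, $B_R$ is the closed ball of radius $R$ about the origin.

**Small noise.** If $Y$ solves (1) with noise $\varepsilon Z$ and drift $b$, then $Y/\varepsilon$ solves (1) with noise $Z$ and drift $\varepsilon^{-1}b(t,\varepsilon x)$. It therefore suffices to prove Theorems 1 and 2 with noise $\varepsilon Z$, for one $\varepsilon>0$.

**Limits.** Let $X^n=X_0+A^n+\varepsilon Z$, where the $A^n$ are adapted, vanish at $0$, and share a deterministic modulus of continuity. Then $(X_0,A^n,Z)$ is tight in $\mathbb R^d\times C\times D$.

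After passing to a subsequence and changing the probability space, the triples converge almost surely to some $(X_0,A,Z)$. Independence of the increments of $Z$ from the past passes to the limit. Hence $Z$ is a Lévy process for the filtration of the limit triple.

Put $X=X_0+A+\varepsilon Z$. Since $Z$ has no fixed jumps, the triples and $X^n_t$ converge almost surely at each fixed $t$. To obtain a weak solution, it remains only to identify $A$.

**Perturbed flows.** A *driver* is a triple $\omega=(c,\zeta,w)$. Here $|c|\le1/8$, and $\zeta:[0,1]\to\mathbb R$ and $w:[0,1]\to\mathbb R^m$ are càdlàg and vanish at $0$. Put $\|\omega\|=\max(\sup|\zeta|,\sup|w|)$. For a field $v$ on $\mathbb R\times\mathbb R^m$, consider
$$x(t)=x(0)+\int_0^t v\big(s+c+\zeta(s),\,x(s)\big)\,ds+w(t),\qquad 0\le t\le1. \tag{3}$$
The perturbation $c+\zeta$ of the clock is needed only for Theorem 2.

For $f\in C_c^\infty(\mathbb R\times\mathbb R^m;\mathbb R^m)$, let $\Phi_f$ be the flow map of $\dot x=f(t,x)$ from $t=-\infty$ to $t=+\infty$. We use two facts about a solution of (3) on an interval $[a,a']$.

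**(A)** Suppose the integrand on $[a,a']$ is that of such a field $f$, and $[a+c,a'+c]$ contains the time support of $f$. Then
$$|x(a')-\Phi_f(x(a))|\le C_f\|\omega\|.$$
This is Gronwall's inequality.

**(B)** Suppose the integrand on $[a,a']$ is integrable and vanishes whenever $|x(t)|>200r$, and that $\|\omega\|\le r/4$. Then
$$|x(a')-x(a)|\le401r.$$
Indeed, $x-w$ is continuous, and it is locally constant wherever $|x-w|>200r+\|\omega\|$. So it is either constant or confined to the ball of that radius. The displacement of $x$ is at most $400r+4\|\omega\|$.

## 3. A majority gate

Fix $0<r\le10^{-4}$ with $\tau:=r^\alpha\le10^{-2}$. Write $x=(y,z)\in\mathbb R\times\mathbb R^{m-1}$, with $z$ absent if $m=1$. Let $\mathcal V$ be the set of smooth fields supported in $[\frac14,\frac34]\times B_{200}$.

For $v\in\mathcal V$ and $\sigma=\pm1$, say that $(v,\omega)$ **votes** $\sigma$ if every solution of (3) satisfies
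$$\sigma y(0)\ge-1,\ \ |z(0)|\le1\quad\Longrightarrow\quad\sigma y(1)\ge1 .$$
By continuity in $x(0)$, this is a measurable condition on $\omega$.

### Connectors

Let $\theta$ be a smooth increasing diffeomorphism of $\mathbb R$ that equals the identity outside $(-100,100)$. Let $J\subset[\frac14,\frac34]$ be an interval. Choose a smooth nondecreasing $\lambda$ going from $0$ to $1$, with $\lambda'$ supported in $J$, and put $\theta_t=(1-\lambda(t))\,\mathrm{id}+\lambda(t)\theta$.

Take smooth cutoffs with $\mathbf 1_{B_2}\le\chi\le\mathbf 1_{B_3}$ and $\mathbf 1_{[-100,100]}\le\chi_1\le\mathbf 1_{[-101,101]}$. The *connector for $\theta$ on $J$* is
$$f(t,y,z)=\lambda'(t)\chi(z)\Big((\theta-\mathrm{id})(\theta_t^{-1}(y)),\ -\log(4/r)\,\chi_1(y)\,z\Big).$$
It belongs to $\mathcal V$. For $|z|\le2$,
$$\Phi_f(y,z)=(\theta(y),\tilde z),\qquad|\tilde z|\le|z|,\qquad|\tilde z|\le r/2\ \text{ if }|\theta(y)|\le100. \tag{4}$$

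### The gate

Let $g$ be smooth, odd and nondecreasing, with $g=10$ on $[1,\infty)$. Put
$$(k_1,k_2,k_3,k_4)=(0,10,-10,0).$$
Choose smooth increasing diffeomorphisms $\phi_1,\dots,\phi_4$ of $\mathbb R$, equal to the identity outside $(-100,100)$, with
$$\phi_i(y)=k_i+y+g(y/r)\qquad\text{for }|y|\le50 .$$
Put $\phi_0=\phi_5=\mathrm{id}$ and $s_j=0.25+0.1j$. For $j=0,\dots,4$, let $u_j$ be the connector for $\phi_{j+1}^{-1}\circ\phi_j$ on $[s_j+0.03,\,s_j+0.07]$. Define
$$u=\sum_{j=0}^4u_j,\qquad S_iv(t,x)=\frac r\tau\,v\Big(\frac{t-s_i}\tau,\frac xr\Big),\qquad Tv=u+\sum_{i=1}^4S_iv. \tag{5}$$
Then $T$ maps $\mathcal V$ into $\mathcal V$.

The chart $\phi_i$ magnifies $[-r,r]$ to about $[k_i-10,k_i+10]$. Read in these charts, the particle starts near $0$, and the first small copy of $v$ sends it to $\pm10$. The second copy acts at $10$ and the third at $-10$. They either confirm the first vote or return the particle to $0$, where the fourth copy breaks the tie.

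For a driver $\omega$ and $i=1,\dots,4$, put $t_i=s_i-c$ and
$$\omega^i=(c^i,\zeta^i,w^i)=\Big(\frac{\zeta(t_i)}\tau,\ \frac{\zeta(t_i+\tau\,\cdot)-\zeta(t_i)}\tau,\ \frac{w(t_i+\tau\,\cdot)-w(t_i)}r\Big).$$
This is a driver whenever $|c^i|\le1/8$, and in particular when $\|\omega\|\le\tau/8$.

**Lemma 4.** There is $\eta\in(0,\min(r,\tau)/8]$ with the following property, for all $v\in\mathcal V$ and $\sigma=\pm1$. If $\|\omega\|\le\eta$ and $(v,\omega^i)$ votes $\sigma$ for at least three indices $i$, then $(Tv,\omega)$ votes $\sigma$.

*Proof.* Let $x=(y,z)$ solve (3) for $Tv$, with $\sigma y(0)\ge-1$ and $|z(0)|\le1$. The four windows $[t_i,t_i+\tau]$ leave five gaps in $[0,1]$, numbered $0,\dots,4$. Since $|\zeta|\le\tau/8$:

- On window $i$ only $S_iv$ acts, so (B) applies. Also, $x(t_i+\tau\,\cdot)/r$ solves (3) for $(v,\omega^i)$.
- On gap $j$ only $u_j$ acts, and (A) applies.

Choose $\eta$ so small that each error in (A) is at most $r/2$ and at most $1/(2\max_i\operatorname{Lip}\phi_i)$. This choice does not depend on $v$.

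By (4), (A), (B) and induction, $|z|\le1+5r/2+4\cdot401r<2$ at all endpoints of gaps. Applying (4) again gives
$$|z(t_i)|\le r\quad\text{or}\quad|y(t_i)|\ge99,\qquad i=1,\dots,4. \tag{6}$$
Put $\xi_0=y(0)$ and $\xi_i=\phi_i(y(t_i+\tau))$. By the choice of connectors,
$$|\phi_i(y(t_i))-\xi_{i-1}|\le\tfrac12,\qquad|y(1)-\xi_4|\le\tfrac12. \tag{7}$$

Suppose that $\sigma\xi_{i-1}\ge l$ for some $|l|\le20$. We claim the following.

- **(R1)** In all cases, $\sigma\xi_i\ge\min(l,\sigma k_i-10)-1$.
- **(R2)** If $l\ge\sigma k_i+11$, then $\sigma\xi_i\ge l-1$.
- **(R3)** If $l\ge\sigma k_i-9$ and $(v,\omega^i)$ votes $\sigma$, then $\sigma\xi_i\ge\sigma k_i+10$.

Since $g$ is odd, reflection in $y$ replaces $k_i$ by $-k_i$. So it suffices to give the argument for $\sigma=1$.

Define $y^*$ by $\phi_i(y^*)=l-\frac12$. Then $|y^*|\le31$, and $y(t_i)\ge y^*$ by (7). By (B),
$$\xi_i\ge\phi_i(y^*-401r).$$
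If $y^*\le-r$, the right side equals $l-\frac12-401r\ge l-1$. Otherwise it is at least $\phi_i(-402r)\ge k_i-11$. This proves (R1).

In (R2) we have $y^*\ge\frac12$, so the right side again equals $l-\frac12-401r$.

In (R3) we have $y(t_i)\ge y^*\ge-r$. If $|z(t_i)|\le r$, the vote gives $y(t_i+\tau)\ge r$. Otherwise $y(t_i)\ge99$ by (6), and (B) gives the same conclusion. Hence $\xi_i\ge\phi_i(r)\ge k_i+10$.

Starting from $l=-1$, the rules give the following lower bounds for $(\sigma\xi_1,\dots,\sigma\xi_4)$.

| index not assumed to vote $\sigma$ | $\sigma=+1$ | $\sigma=-1$ |
|---|---|---|
| 1 | $-11,\ -12,\ 0,\ 10$ | $-11,\ 0,\ -1,\ 10$ |
| 2 | $10,\ -1,\ 0,\ 10$ | $10,\ 9,\ 20,\ 19$ |
| 3 | $10,\ 20,\ 19,\ 18$ | $10,\ 9,\ -1,\ 10$ |
| 4 | $10,\ 20,\ 19,\ 18$ | $10,\ 9,\ 20,\ 19$ |

In every case $\sigma\xi_4\ge10$, so $\sigma y(1)\ge1$ by (7). ∎

### Iteration

Let $v_0^\sigma$ be a connector for a diffeomorphism with $\theta(-\sigma)=2\sigma$. By (A), after decreasing $\eta$, the pair $(v_0^\sigma,\omega)$ votes $\sigma$ whenever $\|\omega\|\le\eta$. Put $v_n^\sigma=T^nv_0^\sigma$.

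**Proposition 5.** Let $(V,W)$ be a symmetric $\alpha$-stable Lévy process in $\mathbb R\times\mathbb R^m$, with $V\equiv0$ if $\alpha>1$. There is $\varepsilon>0$ such that, for all $n\ge0$, $\sigma=\pm1$, $|c|\le1/8$ and $\kappa\in[0,1]$, the driver $\omega=(c,\kappa\varepsilon V,\varepsilon W)$ satisfies
$$\mathbb P\big((v_n^\sigma,\omega)\text{ votes }\sigma\big)\ge\tfrac{11}{12}.$$

*Proof.* Choose $\varepsilon$ so that $\mathbb P(\|\omega\|>\eta)\le1/24$ when $\kappa=1$. Let $p_n$ be the supremum of the failure probability over $\sigma,c,\kappa$. Then $p_0\le1/24$.

Fix $\sigma,c,\kappa$, so that the times $t_i$ are deterministic. Let $(\mathcal F_t)$ be the filtration of $(V,W)$, and put
$$E_i=\{|c^i|\le\tfrac18\text{ and }(v_n^\sigma,\omega^i)\text{ does not vote }\sigma\}\in\mathcal F_{t_i+\tau}.$$
The offset $c^i$ is $\mathcal F_{t_i}$-measurable. The pair $(\zeta^i,w^i)$ is independent of $\mathcal F_{t_i}$. Since $\tau=r^\alpha$, it has the law of $(\kappa r^{1-\alpha}\varepsilon V,\varepsilon W)$.

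Either $\kappa r^{1-\alpha}\le1$ or $V\equiv0$. Thus $\mathbb P(E_i\mid\mathcal F_{t_i})\le p_n$, and $\mathbb P(E_i\cap E_j)\le p_n^2$ for $i<j$. Lemma 4 gives
$$p_{n+1}\le\tfrac1{24}+6p_n^2 .$$
By induction, $p_n\le1/12$. ∎

### The common limit

For a word $I=(i_1,\dots,i_n)$, put $S_I=S_{i_1}\cdots S_{i_n}$. For a suitable $s_I$,
$$S_If(t,x)=r^{n(1-\alpha)}f\big((t-s_I)/\tau^n,\ x/r^n\big).$$
The compact sets $\mathcal C_n=\bigcup_{|I|=n}[s_I,s_I+\tau^n]$ decrease and have measure $(4\tau)^n$. Their intersection $\mathcal C$ is null.

The fields $S_Iu$ have pairwise disjoint time supports. Therefore
$$v_\infty=\sum_{n\ge0}\sum_{|I|=n}S_Iu \tag{8}$$
is single-scale, and it is smooth for $t\notin\mathcal C$. Also,
$$v_n^\sigma=\sum_{|I|<n}S_Iu+\sum_{|I|=n}S_Iv_0^\sigma .$$
So $v_n^\sigma=v_\infty$ for $t\notin\mathcal C_n$. Each $S_i$ multiplies the $L^1_tL^\infty_x$ norm by $r$. Hence, for both signs $\sigma$,
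$$v_\infty\in L^1_tL^\infty_x,\qquad\|v_n^\sigma-v_\infty\|_{L^1_tL^\infty_x}\le C(4r)^n. \tag{9}$$

## 4. Non-uniqueness

### Proof of Theorem 1(a)

Take $m=d$ and $(V,W)=(0,Z)$, with $\varepsilon$ from Proposition 5. Put
$$b(t,x)=v_\infty(t-1,x),\qquad b_n^\sigma(t,x)=v_n^\sigma(t-1,x).$$
Let $X^{n,\sigma}$ solve the equation with smooth drift $b_n^\sigma$, noise $\varepsilon Z$ and the given initial law.

The drifts vanish on $[0,1]$. So
$$\gamma:=\mathbb P(|X_1^{n,\sigma}|\le1)=\mathbb P(|X_0+\varepsilon Z_1|\le1)$$
is positive and independent of $n$ and $\sigma$. The noise increments after time $1$ are independent of this event. Proposition 5 with $c=0$ gives
$$\mathbb P\big(|X_1^{n,\sigma}|\le1,\ \sigma e_1\cdot X_2^{n,\sigma}\ge1\big)\ge\tfrac{11}{12}\gamma. \tag{10}$$

By (9), the drift integrals share a deterministic modulus of continuity. Let $X^\sigma$ be a limit as in Section 2. By (9), continuity of $b(t,\cdot)$ and dominated convergence, $X^\sigma$ is a weak solution with drift $b$.

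The conditions in (10) are closed, so (10) also holds for $X^\sigma$. The events for $\sigma=\pm1$ are disjoint subsets of an event of probability $\gamma$. If $X^+$ and $X^-$ had the same law, we would obtain $\gamma\ge\frac{22}{12}\gamma$, a contradiction. ∎

### Proof of Theorem 1(c)

Choose $r$ so that also $4r^\delta<1$. Up to a null set, $[0,2]$ consists of $[0,1]$ and the components of the sets $1+(\mathcal C_n\setminus\mathcal C_{n+1})$, $n\ge0$. At level $n$ there are $5\cdot4^n$ components. Each has length at most $r^{2n}$, and $|b|\le Cr^{-n}$ on it.

Let $J$ be such a component, with left endpoint $a$, and let $X$ be any weak solution. Then $\int_J\|b(t)\|_\infty^2dt\le C$. By Girsanov's theorem, there is a measure $\mathbb Q$ under which $(X_t-X_a)/\varepsilon$ is a Brownian motion on $J$, independent of $X_a$. Each $\mathbb Q$-moment of $d\mathbb P/d\mathbb Q$ is bounded independently of $J$.

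Hölder's inequality gives
$$\mathbb E|f(t,X_t)|\le C(t-a)^{-d/(2p)}\|f(t)\|_p,\qquad t\in J .$$
Hölder's inequality in time then gives
$$\mathbb E\int_J|f(t,X_t)|\,dt\le Cr^{n(2-d/p-2/q)}\|f\|_{L^q_tL^p_x}\le Cr^{n\delta}\|f\|_{L^q_tL^p_x}.$$
The interval $[0,1]$ is treated in the same way. The sum over all intervals converges because $4r^\delta<1$. ∎

### Proof of Theorem 2

Take $m=1$ and $(V,W)=(Z^2,Z^1)$, with $\varepsilon$ from Proposition 5. We use the second coordinate as a clock:
$$b(x)=\big(v_\infty(x_2,x_1),1,0,\dots,0\big),\qquad b_n^\sigma(x)=\big(v_n^\sigma(x_2,x_1),1,0,\dots,0\big).$$
Since $\alpha\le1$, all these fields are bounded by a single constant $K\ge1$.

*Regularity for $\alpha<1$.* If $|I|=n$, then $|S_Iu|\le Cr^{n(1-\alpha)}$. Since $\tau\ge r$, the Lipschitz constant of $S_Iu$ in both variables is at most $Cr^{-n\alpha}$. Interpolation gives $[S_Iu]_{C^{1-\alpha}}\le C$. At any point at most one term of (8) is nonzero, so $[b]_{C^{1-\alpha}}\le2C$.

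*Two solutions.* Let $X^{n,\sigma}$ be the solution with drift $b_n^\sigma$ and noise $\varepsilon Z$, and let $X^\sigma$ be a limit. Its second coordinate is $X_0^2+t+\varepsilon Z_t^2$, which has a density for $t>0$. So it lies outside $\mathcal C$ almost surely.

Near any point with $x_2\notin\mathcal C$, the field $b$ is continuous and equals $b_n^\sigma$ for large $n$. By bounded convergence, $X^\sigma$ is a weak solution with drift $b$.

*The laws differ.* Put $t_0=1/(16K)$ and
$$\Gamma=\{|X_0+\varepsilon Z_{t_0}|\le\tfrac1{16}\}.$$
Then $\mathbb P(\Gamma)>0$, and $|X_{t_0}^{n,\sigma}|\le1/8$ on $\Gamma$. On $\Gamma$, the first coordinate of $X^{n,\sigma}_{t_0+\cdot}$ solves (3) for $v_n^\sigma$ and the driver
$$\big(e_2\cdot X_{t_0}^{n,\sigma},\ \varepsilon(Z^2_{t_0+\cdot}-Z^2_{t_0}),\ \varepsilon(Z^1_{t_0+\cdot}-Z^1_{t_0})\big).$$
Apply Proposition 5 conditionally on the past at time $t_0$, and pass to the limit:
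$$\mathbb P\big(\Gamma\cap\{\sigma e_1\cdot X^\sigma_{t_0+1}\ge1\}\big)\ge\tfrac{11}{12}\mathbb P(\Gamma).$$
Since $X_0+\varepsilon Z_{t_0}=X_{t_0}-\int_0^{t_0}b(X_s)ds$, the event $\Gamma$ is the same functional of the path for both solutions. As before, the laws differ. ∎

## 5. Non-existence: proof of Theorem 1(b)

We now use so many small copies that the total distance travelled under the drift is infinite.

Let $m=d$, $\tau=r^\alpha$ and $N=\lceil2/r\rceil+1$. Since $\alpha>1$, we can choose $r\le10^{-4}$ with $(2N+1)\tau\le1$. Redefine $s_i=2i\tau$ for $i=1,\dots,N$. Choose smooth fields $u_0,\dots,u_N$, supported in $B_{200}$ in space, as follows.

- The time support of $u_0$ is compact in $(0,\tau)$, and $\Phi_{u_0}(x)=x+e_1$ on $B_1$.
- For $i\ge1$, the time support of $u_i$ is compact in $(s_i-\tau,s_i)$, and $\Phi_{u_i}(B_3)\subset B_{r/2}$.

Put $u=\sum_{i=0}^Nu_i$. Define $S_i$ as in (5), and $v_\infty$ as in (8) using words in $N$ letters. The time supports are again disjoint. So $v_\infty$ is single-scale, is supported in $B_{200}$ in space, and satisfies $v_\infty=u+\sum_iS_iv_\infty$.

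We use only drivers $(0,0,w)$, and write $w^i=(w(s_i+\tau\,\cdot)-w(s_i))/r$. Call $x$ a *$w$-path* if it solves (3) for $v_\infty$, with $|x(0)|\le1$ and
$$\mathcal I(x):=\int_0^1|v_\infty(t,x(t))|\,dt<\infty .$$
Choose $\eta\le r/4$ so small that the errors in (A) for $u_0,\dots,u_N$ are at most $r/2$.

Suppose $\sup|w|\le\eta$ and $x$ is a $w$-path. Then $|x(\tau)-x(0)-e_1|\le r/2$. Thus $\mathcal I(x)\ge1/2$ and $|x(\tau)|\le3$. Alternating (A) and (B) gives
$$|x(s_i)|\le r,\qquad|x(s_i+\tau)|\le402r\le3,\qquad i=1,\dots,N.$$
Hence $x^i=x(s_i+\tau\,\cdot)/r$ is a $w^i$-path, and
$$\mathcal I(x)\ge r\sum_{i=1}^N\mathcal I(x^i). \tag{11}$$

Call $w$ *$0$-good* if $\sup|w|\le\eta$. Call it *$(n+1)$-good* if it is $0$-good and at least $N-1$ of the $w^i$ are $n$-good. These conditions become stronger as $n$ increases.

Since $(N-1)r\ge2$, induction using (11) shows that $\mathcal I(x)\ge2^{n-1}$ for every $w$-path when $w$ is $n$-good. So if $w$ is $n$-good for all $n$, no $w$-path exists.

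Let $q_n$ be the probability that $\varepsilon Z|_{[0,1]}$ is not $n$-good. Choose $\varepsilon$ with $q_0\le1/(2N^2)$. For $w=\varepsilon Z$, the $w^i$ are independent copies of $w$. Hence
$$q_{n+1}\le\frac1{2N^2}+\frac{N^2}2q_n^2,$$
and $q_n\le N^{-2}$ for all $n$. Thus $\varepsilon Z$ is $n$-good for all $n$ with probability at least $1-N^{-2}$.

Take $b(t,x)=v_\infty(t-1,x)$, and suppose $X$ is a weak solution with noise $\varepsilon Z$. The event $\{|X_1|\le1\}=\{|X_0+\varepsilon Z_1|\le1\}$ has positive probability. It is independent of $w=\varepsilon(Z_{1+\cdot}-Z_1)$. So with positive probability, $X_{1+\cdot}$ is a $w$-path and $w$ is $n$-good for all $n$. This is a contradiction. ∎

## 6. Existence for $\alpha=1$: proof of Theorem 3

Functions in this section are $\mathbb Z^d$-periodic, and unmarked integrals are over $\mathbb T^d$. Convolution kernels are defined on $\mathbb R^d$.

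For a smooth function $\rho>0$, a smooth vector field $a$ and a kernel $h\ge0$, put
$$\mathcal N_h(\rho)=\int\!\int_{\mathbb R^d}\big(\sqrt{\rho(x+z)}-\sqrt{\rho(x)}\big)^2h(z)\,dz\,dx,$$
$$\mathcal D_h(\rho,a)=\int\!\int_{\mathbb R^d}\rho(x)\,|a(x+z)-a(x)|^2h(z)\,dz\,dx .$$
We omit the subscript when $h(z)=|z|^{-d-1}$.

**Lemma 6 (freezing).** Let $q$ be an even probability density, and let $k$ be a kernel of integral zero with $|k|\le Kq$. Then
$$\int\frac{|k*\rho|^2}{q*\rho}\le4K^2\mathcal N_{q*q}(\rho),\qquad\int(q*\rho)\,|k*a|^2\le K^2\mathcal D_{q*q}(\rho,a). \tag{12}$$
Moreover,
$$\Big|\int a\cdot\nabla\rho\Big|\le C_d\,\mathcal N(\rho)^{1/2}\,\mathcal D(\rho,a)^{1/2}. \tag{13}$$

*Proof.* We have
$$k*\rho(y)=\iint_{\mathbb R^{2d}}q(y-x)k(y-x')\big(\rho(x')-\rho(x)\big)\,dx\,dx'.$$
Factor $\rho(x')-\rho(x)$ as a difference of squares and apply Cauchy–Schwarz:
$$|k*\rho(y)|^2\le4K^2(q*\rho)(y)\iint_{\mathbb R^{2d}}q(y-x)q(y-x')\big(\sqrt{\rho(x')}-\sqrt{\rho(x)}\big)^2dx\,dx'.$$
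Dividing by $q*\rho$ and integrating in $y$ proves the first bound in (12).

For the second, freeze $a$ at any point $x$. Since $k$ has integral zero,
$$|k*a(y)|^2\le K^2\int_{\mathbb R^d}q(y-x')\,|a(x')-a(x)|^2dx'.$$
Multiply by $q(y-x)\rho(x)$ and integrate in $x$ and $y$.

For (13), choose a real radial $\varphi\in C_c^\infty$, supported in $B_1$, of integral zero, with $\int_0^\infty\hat\varphi(\lambda\xi)^2\,d\lambda/\lambda=1$ for $\xi\ne0$. Put $\varphi_\lambda=\lambda^{-d}\varphi(\cdot/\lambda)$. By Parseval,
$$\int a\cdot\nabla\rho=\int_0^\infty\!\int(\varphi_\lambda*a)\cdot(\nabla\varphi_\lambda*\rho)\,\frac{d\lambda}\lambda .$$
Let $q_\lambda$ be the uniform density on $B_\lambda$, and let $h_\lambda=q_\lambda*q_\lambda$. Then $|\varphi_\lambda|+\lambda|\nabla\varphi_\lambda|\le Cq_\lambda$. By Cauchy–Schwarz and (12),
$$\Big|\int a\cdot\nabla\rho\Big|\le C\int_0^\infty\mathcal N_{h_\lambda}(\rho)^{1/2}\,\mathcal D_{h_\lambda}(\rho,a)^{1/2}\,\frac{d\lambda}{\lambda^2}.$$
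Apply Cauchy–Schwarz in $\lambda$, and use
$$\int_0^\infty h_\lambda(z)\,\frac{d\lambda}{\lambda^2}\le C\int_{|z|/2}^\infty\lambda^{-d-2}d\lambda\le C|z|^{-d-1}.\qquad∎$$

Let $p_s(x)=c_ds(s^2+|x|^2)^{-(d+1)/2}$ be the Poisson kernel, and let $\bar p_s$ be its periodization. Following Krylov's mollification as used in [CMP], define
$$\rho_s(t,x)=\mathbb E\,\bar p_s(x-X_t),\qquad a_s(t,x)=\frac{\mathbb E[\beta_t\,\bar p_s(x-X_t)]}{\rho_s(t,x)}.$$
Both are smooth in $(s,x)$, and $|a_s|\le M$. For fixed $s$, $\rho_s$ is bounded above and below by positive constants.

Let $L$ and $\nu$ be the generator and Lévy measure of $Z$. By Itô's formula, $\rho_s$ is Lipschitz in $t$ and
$$\partial_t\rho_s=L\rho_s-\operatorname{div}(a_s\rho_s). \tag{14}$$
We bound the entropy $H(s,t)=\int\rho_s\log\rho_s$. By Jensen's inequality and $\rho_s\le Cs^{-d}$,
$$0\le H(s,t)\le C+d\log(1/s),\qquad 0<s\le1. \tag{15}$$

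**Step 1: the freezing errors are square-summable.** Fix $t$, and put $\Lambda=(-\Delta)^{1/2}$. Both $\rho_s$ and $a_s\rho_s$ solve $\partial_sf=-\Lambda f$. Writing $\rho_s|a_s|^2=|a_s\rho_s|^2/\rho_s$, we get
$$\partial_s\int\rho_s|a_s|^2=\int\rho_s\big(\Lambda|a_s|^2-2a_s\cdot\Lambda a_s\big)=-c_d\,\mathcal D(\rho_s,a_s).$$
Since $0\le\int\rho_s|a_s|^2\le M^2$,
$$\int_0^\infty\mathcal D(\rho_s,a_s)\,ds\le CM^2. \tag{16}$$

**Step 2: dissipation in time.** Use $(A-B)(\log A-\log B)\ge4(\sqrt A-\sqrt B)^2$, then Parseval and $\psi(\xi)\ge c|\xi|$:
$$-\int L\rho_s\,\log\rho_s\ge2\int\!\int_{\mathbb R^d}\big(\sqrt{\rho_s(x+z)}-\sqrt{\rho_s(x)}\big)^2\nu(dz)\,dx\ge c\,\mathcal N(\rho_s).$$
By (14), (13) and Young's inequality, for almost every $t$,
$$\partial_tH\le-c\,\mathcal N(\rho_s)+\int a_s\cdot\nabla\rho_s\le-\frac c2\,\mathcal N(\rho_s)+C\,\mathcal D(\rho_s,a_s).$$
Integrate in $t$ and then in $s$. The bound (15) is integrable in $s$, so (16) gives
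$$\int_0^1\!\int_0^2\mathcal N(\rho_s)\,dt\,ds\le C(1+M^2). \tag{17}$$

**Step 3: removing the mollification.** Since $\partial_s^2\rho_s=-\Delta\rho_s$,
$$\partial_s^2H=\int\frac{|\partial_s\rho_s|^2+|\nabla\rho_s|^2}{\rho_s}.$$
At parameter $2s$, the denominator is $p_s*\rho_s$, and the two derivatives are $(\partial_sp_s)*\rho_s$ and $(\nabla p_s)*\rho_s$. These two kernels have integral zero and are bounded by $Cs^{-1}p_s$. Also $p_s*p_s(z)=p_{2s}(z)\le Cs|z|^{-d-1}$. Thus (12) gives
$$0\le(\partial_s^2H)(2s,t)\le Cs^{-1}\mathcal N(\rho_s).$$
At $s=2$, both $H$ and $\partial_sH$ are bounded by a constant depending only on $d$. For $0<\delta\le1$, Taylor's formula gives
$$H(\delta,t)\le C+\int_\delta^2(s-\delta)\,\partial_s^2H(s,t)\,ds\le C+C\int_0^1\mathcal N(\rho_s)\,ds .$$
By (17) and $\rho\log^+\rho\le\rho\log\rho+1$,
$$\sup_{0<\delta\le1}\int_0^2\!\int\rho_\delta\log^+\rho_\delta\,dx\,dt\le C(1+M^2). \tag{18}$$

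**Step 4: proof of (2).** Let $G\subset[0,2]\times\mathbb T^d$ be relatively open, with $0<|G|<1$. Split $G$ according to whether $\rho_\delta\le|G|^{-1/2}$. By (18),
$$\iint_G\rho_\delta\le|G|^{1/2}+\frac{C(1+M^2)}{\log(1/|G|)}\le\frac{C'(1+M^2)}{\log(1/|G|)}.$$
As $\delta\to0$, $\rho_\delta\,dx\,dt$ converges weakly to the occupation measure of $(t,X_t\bmod\mathbb Z^d)$. So that measure obeys the same bound on open sets.

Projection to the torus maps open sets to open sets and does not increase Lebesgue measure. This proves (2) for open sets. Outer regularity gives it for Borel sets.

**Step 5: existence.** Let $|b|\le M$. Choose mollifications $b_n$ with $|b_n|\le M$ and $b_n\to b$ almost everywhere. Let $X^n$ be the corresponding solutions, and let $X$ be a limit as in Section 2.

Each $X^n$ satisfies (2). So does $X$, by Fatou's lemma on open sets and outer regularity. The variables $\sup_t|X^n_t|$ are tight, and $b_k\to b$ locally in measure. Hence (2) gives
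$$\lim_{k\to\infty}\ \sup_{Y\in\{X,X^1,X^2,\dots\}}\mathbb E\int_0^2|b_k-b|(t,Y_t)\,dt=0 .$$
For fixed $k$, bounded convergence gives $\mathbb E\int_0^2|b_k(t,X_t^n)-b_k(t,X_t)|\,dt\to0$. By the triangle inequality,
$$\mathbb E\int_0^2|b_n(t,X_t^n)-b(t,X_t)|\,dt\to0 .$$
Thus $X$ is a weak solution of (1). ∎
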